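\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[left=3.2cm,right=3.2cm,top=3cm,bottom=3cm]{geometry}
\usepackage{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[thm]{Definition}
\newtheorem{construction}[thm]{Construction}
\newtheorem{example}[thm]{Example}
\newtheorem{remark}[thm]{Remark}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Gm}{\mathbb{G}_m}
\newcommand{\T}{\mathbf{T}}
\newcommand{\B}{\mathbf{B}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\VV}{\mathcal{V}}
\newcommand{\WW}{\mathcal{W}}
\newcommand{\LL}{\mathcal{L}}
\newcommand{\PP}{\mathcal{P}}
\newcommand{\NN}{\mathcal{N}}
\newcommand{\KK}{\mathcal{K}}
\newcommand{\Ag}{\mathcal{A}_g}
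\newcommand{\Ef}{\mathsf{E}}
\newcommand{\Mf}{\mathsf{M}}
\newcommand{\Zor}{\Z^{\mathrm{or}}}
\newcommand{\an}{\mathrm{an}}
\newcommand{\can}{\mathrm{can}}
\newcommand{\TMF}{\mathrm{TMF}}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Ell}{Ell}
\DeclareMathOperator{\res}{res}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\Tw}{Tw}
\DeclareMathOperator*{\colim}{colim}

\begin{document}
\title[Equivariant elliptic cohomology and special cycles]{Equivariant elliptic cohomology and the integral modularity of special cycles}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We compute the restriction map on the twisted torus-equivariant elliptic cohomology of a point, equivariantly for the orthogonal group of the twist. Its $q$-expansion is the generating series of special cycles. We deduce that the modularity theorem of Kudla and Millson holds in integral cohomology, torsion included, for even lattices of any signature and in any genus.
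\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}
This article identifies the theta series that equivariant elliptic cohomology attaches to an indefinite lattice. It turns out to be the generating series of special cycles studied by Kudla and Millson. The identification holds over the integers, and so this series is modular already in the integral cohomology of the orthogonal group. In particular, torsion classes have theta lifts. These are modular forms in the sense of Katz, and they need not lift to characteristic zero.

\subsection{Motivation and main results}
Let $\T$ be the circle group and $\T_\Lambda=\T\otimes\Lambda$ the torus with cocharacter lattice $\Lambda$. In the theory of Gepner and Meier \cite{GM}, which follows ideas of Lurie \cite{Lur09}, the $\T_\Lambda$-equivariant elliptic cohomology of a point is the coherent cohomology of a spectral refinement of the abelian variety $E\otimes \Lambda$. Their main computation is
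\[\TMF^{\B\T}\simeq \TMF\oplus\Sigma\TMF.\]
The second summand comes from $H^1(E,\OO_E)$. It has no counterpart in K-theory, and restriction to the trivial group does not see it on homotopy sheaves.

A quadratic form $Q\colon\Lambda\to\Z$, i.e.\ a class in $H^4(B\T_\Lambda;\Z)$, twists the theory by a line bundle $L_\Lambda$ on $E\otimes\Lambda$ (see \cite{Loo}, \cite{Ando}, \cite{Rezk}). If $Q$ is positive definite, the sections of $L_\Lambda$ are theta functions, and restricting to the trivial group produces the theta series of $\Lambda$. The relation between theta series and topological modular forms was brought up by Hopkins \cite{Hop}. Gukov, Krushkal, Meier and Pei \cite{GKMP} use the restriction map to attach an element of $\pi_*\TMF$ to every unimodular lattice, such as the intersection form of a $4$-manifold, and they conjecture that it generalizes the theta series.

What should this generalization be? If $Q$ has signature $(r,s)$, the cohomology of $L_\Lambda$ is concentrated in degree $s$, where it forms a vector bundle $\VV_\Lambda$ on the moduli stack $\mathcal{A}_1$ of elliptic curves. For $s>0$, all of it thus behaves like the summand $\Sigma\TMF$, and the restriction map vanishes on homotopy sheaves. The theta series reappears once we remember the symmetries of $\Lambda$. Let $\Gamma$ be the group of isometries acting trivially on $\Lambda^\vee/\Lambda$. Restriction is a morphism $\VV_\Lambda[-s]\to\OO$ in the $\Gamma$-equivariant derived category. More generally, we may replace $E$ by the universal principally polarized abelian scheme of dimension $g$, over its moduli stack $\Ag$. We obtain a class
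\[\Theta_\Lambda\in\Ext^{gs}_{B\Gamma\times\Ag}(\VV_\Lambda,\OO).\]

There is a classical source of cohomology classes in this degree. The group $\Gamma$ acts on the contractible manifold $D$ of maximal negative definite subspaces of $\Lambda_\R$. For $x\in(\Lambda^\vee)^g$, let $D_x\subset D$ consist of the subspaces orthogonal to all $x_i$. Summing the $D_x$ over all $x$ with Gram matrix $2\beta$ in a coset $\mu\in(\Lambda^\vee/\Lambda)^g$ gives the \emph{special cycle}
\[Z(\beta,\mu)\in H^{gs}(\Gamma;\Zor),\]
where $\Zor$ is an orientation module (see Construction \ref{con:Z}). For $s=1$ these are totally geodesic cycles in arithmetic hyperbolic orbifolds, and for $s=2$ they are algebraic cycles on Shimura varieties. Our main computation, proven as Proposition \ref{prop:basis} and Theorem \ref{thm:main}, is the following.

\begin{thm}
At the cusp, $\VV_\Lambda$ has a canonical basis $(\theta_\mu)$, up to a common sign, and
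\[\Theta_\Lambda(\theta_\mu)=\sum_\beta Z(\beta,\mu)\,q^\beta.\]
\end{thm}

The class $\Theta_\Lambda$ is defined on the whole moduli stack over $\Z$. This leads to our main result, Theorem \ref{thm:modular}.

\begin{thm}\label{thm:intro}
Let $\Lambda$ be an even lattice of signature $(r,s)$ and let $g\geq1$. The series $\sum_\beta Z(\beta,\mu)q^\beta$ are the $q$-expansions of a Siegel modular form of genus $g$ and weight $\frac{r+s}2$ for the Weil representation of $\Lambda$, with coefficients in the abelian group $H^{gs}(\Gamma;\Zor)$.
\end{thm}

Modular forms with coefficients in an abelian group are meant in the sense of Katz \cite{Katz} and Faltings--Chai \cite{FC}. No prime is inverted, not even $2$ or the primes dividing the discriminant. For unimodular $\Lambda$, the theorem says that the series comes from a global section of $\omega^{(r+s)/2}\otimes H^{gs}(\Gamma;\Zor)$ on $\Ag$.

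With complex coefficients, Theorem \ref{thm:intro} is due to Kudla and Millson \cite{KM}, extending work of Hirzebruch and Zagier \cite{HZ}. They also treat hermitian forms and totally real base fields, which we do not consider. For $s=2$ there are refinements to rational Chow groups by Borcherds \cite{Bor}, Zhang \cite{Zha} and Bruinier--Westerholt-Raum \cite{BR}. All of these statements discard torsion, and to our knowledge the integral statement is new. We do not use the theorem of Kudla and Millson, so we also obtain a new proof of it for lattices over $\Z$. The only analytic input is the transformation law of theta functions of positive definite lattices.

Here are three consequences. The first is a theta lift for torsion classes.

\begin{cor}\label{cor:lift}
For a subgroup $\Gamma_0\subset\Gamma$ and a class $c\in H_{gs}(\Gamma_0;\Zor/m)$, the intersection numbers $\langle Z(\beta,\mu),c\rangle$ are the Fourier coefficients of a Siegel modular form over $\Z/m$.
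\end{cor}

For instance, the Hasse invariant is such a lift, for every prime and every genus (Example \ref{ex:Hasse}).

\begin{cor}\label{cor:Pic}
In signature $(r,2)$ with $r\geq3$, the generating series of Heegner divisors is modular with coefficients in the integral Picard group of the complex Shimura stack.
\end{cor}

\begin{cor}\label{cor:Sturm}
If $\Lambda$ is unimodular and $g=1$, every special cycle is an integral linear combination of the $Z(m)$ with $m\leq\frac{r+s}{24}$.
\end{cor}

In Section \ref{sec:TMF} we return to topological modular forms. We show that in any family of unimodular twists the restriction map defines a twisted $\TMF$-class whose leading term in Tate K-theory is the Kudla--Millson series. For an even positive definite unimodular lattice we recover the theta series, up to sign and a power of the discriminant, as predicted in \cite{GKMP}.

\subsection{The construction of $\theta_\mu$}
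Suppose that $g=1$. Over the Tate curve, $E\otimes\Lambda$ is a quotient of the analytic torus $\Gm\otimes\Lambda$, and the series $\sum_{x\in\mu}q^{Q(x)}z^x$ satisfies the functional equation of a section of $L_\Lambda$. It diverges unless $Q$ is positive definite. Now the analytic torus lies over $\Lambda_\R$ by means of the valuation, and so we may multiply each term by a cochain on $\Lambda_\R$. If $\tau$ is a Thom cocycle of a maximal positive definite subspace, then
\[\sum_{x\in\mu}\tau(\,\cdot+x)\,q^{Q(x)}z^x\]
converges, as only vectors near this subspace contribute. This is a \v{C}ech cocycle representing $\theta_\mu$. Evaluating it at the origin amounts to restricting the Thom class to the points $x$, and this is one way to define special cycles.

Each ingredient has precedents. Kings and Sprang \cite{KS} obtain integral Eisenstein classes from the equivariant coherent cohomology of abelian schemes; see also \cite{BCG} and \cite{SV}. The role of Thom classes in Kudla--Millson theory was explained by Garc\'ia \cite{Gar} and Branchereau \cite{Bra}. Summing an indefinite theta series over a positive cone is familiar from \cite{GZ} and \cite{Zwe}. Such sums were related to line bundles on abelian varieties by Fukaya \cite{Fuk} and Polishchuk \cite{Pol}, and the fibration over $\Lambda_\R$ is the one used by Kontsevich and Soibelman \cite{KoS}.

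\subsection{Outline of the paper}
Section \ref{sec:cycles} defines the special cycles and gives a combinatorial model for them. In Section \ref{sec:bundles} we construct $\Theta_\Lambda$, and in Section \ref{sec:Tate} we write down a \v{C}ech complex that computes it at the cusp. The two models are compared in Section \ref{sec:computation}. Section \ref{sec:modularity} deduces the modularity theorem and its corollaries, and Section \ref{sec:TMF} treats topological modular forms.

\subsection*{Conventions}
An \emph{even lattice} is a free abelian group $\Lambda$ of finite rank $n$ with a quadratic form $Q\colon\Lambda\to\Z$ such that $(x,y)=Q(x+y)-Q(x)-Q(y)$ is nondegenerate over $\Q$. In its signature $(r,s)$, the number $s$ counts negative directions. We write $\Lambda^\vee\subset\Lambda_\Q$ for the dual lattice and $\Gamma$ for the kernel of $O(\Lambda)\to\mathrm{Aut}(\Lambda^\vee/\Lambda)$. The hyperbolic plane $H$ is $\Z^2$ with $Q(a,b)=ab$, and $E_8$ is positive definite.

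We fix $g\geq 1$ and set
\[d=gs,\qquad Y=\Lambda^g,\qquad Y^\vee=(\Lambda^\vee)^g,\qquad V=\Lambda_\R^g.\]
For $x\in V$, let $\beta(x)$ be the matrix with entries $\frac12(x_i,x_j)$. We give $V$ the quadratic form $Q(x)=\tr\beta(x)$ and an auxiliary norm. The letter $\mu$ denotes a coset in $Y^\vee/Y$, and we drop it if $\Lambda$ is unimodular. Singular cochains with integer coefficients are denoted by $S^*$. The stack $\Ag$ is taken over $\Z$, and $\omega$ is the determinant of its Hodge bundle.

\section{Special cycles}\label{sec:cycles}
We first define the classes $Z(\beta,\mu)$ and then describe them without reference to the symmetric space.

Let $\NN$ be the tautological bundle of rank $s$ on $D$. A point $N\in D$ gives an orthogonal decomposition $V=V_N^+\oplus V_N^-$ with $V_N^-=N^g$. Let $\Pi\subset V\times D$ be the subbundle with fibers $V^+_N$; its quotient is $\NN^g$. We denote by $\Zor$ the orientation module of $\NN^g$. This is a $\Gamma$-module whose underlying group is infinite cyclic, and it is canonically self-dual.

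\begin{definition}
A closed subset $C\subset V$ is \emph{positive} if there are $\delta>0$ and $b\in\R$ such that $Q(u)\geq\delta|u|^2-b$ for all $u\in C$. We set
\[S^*_+(V)=\colim_{C\text{ positive}}S^*(V,V\setminus C).\]
\end{definition}

Positive sets are stable under $\Gamma$, under finite unions and under passage to bounded closed neighborhoods. A positive set contains only finitely many $x\in Y^\vee$ with a given value of $Q$. For compact $W\subset D$, the union of the $V_N^+$ with $N\in W$ is positive.

\begin{lemma}\label{lem:Thom}
For every $N\in D$, the inclusion $S^*(V,V\setminus V_N^+)\to S^*_+(V)$ is a quasi-isomorphism.
\end{lemma}
\begin{proof}
Choose the norm such that $Q(u)=|u^+|^2-|u^-|^2$ for the decomposition given by $N$. The sets $\{|u^-|^2\leq c|u^+|^2+b\}$ with $0\leq c<1$ and $b\geq0$ are cofinal among positive sets. The complement of each of them includes into $V\setminus V_N^+$ by a homotopy equivalence.
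\end{proof}

\begin{construction}\label{con:Z}
Let $X(\beta,\mu)$ be the $\Gamma$-set of all $x\in\mu$ with $\beta(x)=\beta$. Consider the map of complexes of $\Gamma$-modules
\begin{equation}\label{eq:sum}
S^*(V\times D,(V\times D)\setminus\Pi)\to S^*(D),\qquad \tau\mapsto\sum_{x\in X(\beta,\mu)}\tau|_{\{x\}\times D}.
\end{equation}
By the remarks above, the sum is finite on every singular simplex of $D$. As $D$ is contractible, the target is quasi-isomorphic to $\Z$, and the Thom isomorphism identifies the source with $\Zor[-d]$ in the derived category of $\Gamma$-modules. Thus \eqref{eq:sum} defines the \emph{special cycle}
\[Z(\beta,\mu)\in\Ext^d_\Gamma(\Zor,\Z)=H^d(\Gamma;\Zor).\]
\end{construction}

\begin{remark}
The term of $x$ is the pullback of the Thom class of $\NN^g$ along the section obtained by projecting $x$. The zero set of this section is $D_x$, which is empty unless the $x_i$ span a positive definite subspace. In particular, $Z(\beta,\mu)=0$ unless $\beta$ is positive semidefinite. If the span has dimension $k$, the term of $x$ is the class of the suitably cooriented submanifold $D_x$ times the $(g-k)$-th power of the Euler class of $\NN$. Up to orientation conventions, these are thus the classes of \cite{KM}.
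\end{remark}

By a \emph{polytope} we mean the convex hull of a finite nonempty subset of $\Lambda_\Q^g$. Note that single rational points are polytopes. For an open subset $U\subset V$, let $\KK(U)$ be the simplicial set whose $k$-simplices are the tuples $\Delta_\bullet=(\Delta_0,\dots,\Delta_k)$ of polytopes in $U$ with nonempty intersection. Using unnormalized simplicial cochains, we define
\[C_+^*=\colim_{C\text{ positive}}C^*(\KK(V),\KK(V\setminus C);\Z).\]

\begin{prop}\label{prop:model}
The complex $C^*_+$ is isomorphic to $\Zor[-d]$ in the derived category of $\Gamma$-modules. The class $Z(\beta,\mu)$ is represented by the chain map $C_+^*\to\Z$ given in degree zero by
\[\tau\mapsto\sum_{x\in X(\beta,\mu)}\tau(\{x\}).\]
\end{prop}
\begin{proof}
We first show this for $S^*_+(V)$ in place of $C^*_+$. Let $S'$ be the complex of those singular cochains $\tau$ on $V\times D$ such that for every compact $W\subset D$ there is a positive set $C$ with $\tau|_{(V\setminus C)\times W}=0$. We have equivariant maps
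\[S^*(V\times D,(V\times D)\setminus\Pi)\longrightarrow S'\longleftarrow S^*_+(V),\]
and the formula \eqref{eq:sum} extends to $S'$. On $S_+^*(V)$ it gives the sum of the restrictions to the points $x$, followed by $S^*(\mathrm{pt})\to S^*(D)$. It thus suffices to see that both maps are quasi-isomorphisms. Exhaust $D$ by a sequence of closed balls $W$ around a point $N$. Then $S'$ is the limit of the complexes $\colim_C S^*((V,V\setminus C)\times W)$ along surjective quasi-isomorphisms. Hence restriction to $V\times\{N\}$ is a quasi-isomorphism $S'\to S^*_+(V)$. It is a retraction of the second map, and its composite with the first map is a quasi-isomorphism by Lemma \ref{lem:Thom}.

Now let $\widetilde\KK(U)$ be the realization of the \v{C}ech nerve of $\coprod_{\Delta\subset U}\Delta\to U$. This map has local sections, since the interiors of the polytopes cover $U$. Thus $\widetilde\KK(U)\to U$ is a weak equivalence (see e.g.\ \cite{DI}). So is $\widetilde\KK(U)\to|\KK(U)|$, because nonempty intersections of polytopes are convex. Both maps are natural in $U$ and compatible with $\Gamma$. A rational point $x\in U$ defines, through the polytope $\{x\}$, compatible points in all three spaces. We obtain an equivariant zig-zag of quasi-isomorphisms between $S^*_+(V)$ and $C^*_+$ that commutes with evaluation at these points.
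\end{proof}

\section{Theta bundles}\label{sec:bundles}
This section constructs the class $\Theta_\Lambda$. Let $A\to\Ag$ be the universal abelian scheme. The principal polarization turns the Poincar\'e bundle into a line bundle $\PP$ on $A\times A$ whose restriction to the diagonal is relatively ample. All line bundles on abelian schemes will be rigidified along the zero section, so that isomorphisms between them are unique if they exist.

\begin{construction}
Linear forms $\alpha,\alpha'\colon\Lambda\to\Z$ induce a map $(\alpha,\alpha')\colon A\otimes\Lambda\to A\times A$. The line bundle $(\alpha,\alpha')^*\PP$ is symmetric and additive in $\alpha$ and $\alpha'$. We thus obtain a homomorphism from the group $\Sym^2\Hom(\Lambda,\Z)$ of quadratic forms to the group of rigidified line bundles on $A\otimes\Lambda$, natural in $\Lambda$. Let $L_\Lambda$ be the image of $Q$. By naturality and rigidity, $L_\Lambda$ is $\Gamma$-equivariant, compatibly with its trivialization along the zero section.
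\end{construction}

\begin{lemma}\label{lem:index}
Let $\pi\colon A\otimes\Lambda\to\Ag$ be the projection. Then $R^i\pi_*L_\Lambda=0$ for $i\neq d$. The sheaf $\VV_\Lambda=R^d\pi_*L_\Lambda$ is a vector bundle, and its formation commutes with base change.
\end{lemma}
\begin{proof}
A nondegenerate line bundle on an abelian variety over a field has exactly one nonzero cohomology group, and the degree of this group does not change under pullback along an isogeny \cite[\S16]{Mum70}. Choose a sublattice of finite index in $\Lambda$ with an orthogonal basis. On each geometric fiber, the pullback of $L_\Lambda$ along the corresponding isogeny is an external product of $r$ ample and $s$ anti-ample line bundles on $A$. Its cohomology lies in degree $gs$. The lemma follows by cohomology and base change.
\end{proof}

By the K\"unneth formula, $\VV_{\Lambda_1\oplus\Lambda_2}\cong\VV_{\Lambda_1}\otimes\VV_{\Lambda_2}$ for an orthogonal sum.

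\begin{definition}
Restriction to the zero section is a morphism
\[\res\colon \VV_\Lambda[-d]\simeq R\pi_*L_\Lambda\to\OO\]
in the derived category of $\Gamma$-equivariant sheaves of $\OO$-modules on $\Ag$, where $\Gamma$ acts trivially on $\Ag$. We denote its class by $\Theta_\Lambda\in\Ext^d_{B\Gamma\times\Ag}(\VV_\Lambda,\OO)$.
\end{definition}

\begin{example}\label{ex:H}
We have $L_H=\PP$. The derived pushforward of $\PP$ along a projection $A\times A\to A$ is a line bundle on the zero section, placed in degree $g$ \cite[\S13]{Mum70}. Thus restriction to $A\times0$ is an isomorphism
\[\VV_H\xrightarrow{\ \cong\ }R^g\pi_*\OO_A\cong\omega^{-1}.\]
For $g=1$, the target accounts for the summand $\Sigma\TMF$ of $\TMF^{\B\T}$.
\end{example}

\section{The Tate family}\label{sec:Tate}
Our next task is to find an explicit complex of $\Gamma$-modules that computes $R\pi_*L_\Lambda$ at the cusp.

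Take variables $q_{ij}=q_{ji}$ for $1\leq i,j\leq g$. For a symmetric rational matrix $\beta$, set $q^\beta=\prod_{i,j}q_{ij}^{\beta_{ij}}$. Fix an integer $l\geq1$ such that $lQ$ is integral on $\Lambda^\vee$. Let $K$ be the ring of formal series $\sum a_\beta q^\beta$ in the $q_{ij}^{\pm1/l}$, with $a_\beta\in\Z$, that have only finitely many terms with $\tr\beta$ below any given bound. We write $v$ for the smallest trace occurring in such a series. Note that $K=K_0(\!(t)\!)$, where $t=q_{11}^{1/l}$ and $K_0$ is a Laurent polynomial ring over $\Z$. For $g=l=1$ we have $K=\Z(\!(q)\!)$.

Analytic spaces over $K$ will be adic spaces over $(K,K_0[\![t]\!])$. As $K_0[\![t]\!]$ is noetherian, coherent sheaves on affinoids of finite type are acyclic, and analytification preserves the coherent cohomology of projective $K$-schemes (see \cite{Hub} and \cite[Chapter II]{FK}). We use the following form of the construction of Tate and Mumford; see \cite{Mum72}, \cite[Chapter III]{FC} and, for the analytic formulation, \cite{BL}.

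\begin{thm}[Tate, Mumford]\label{thm:Mumford}
There is a principally polarized abelian scheme $A_K$ over $K$ with $A_K^\an=(\Gm^g)^\an/\Z^g$, where $a\in\Z^g$ acts by $(a\cdot z)_i=z_i\prod_jq_{ij}^{a_j}$. Local sections of $\PP$ are the functions on $(\Gm^g\times\Gm^g)^\an$ satisfying
\[f(z,w)=\Big(\prod_{i,j}q_{ij}^{a_ib_j}\Big)z^bw^a\,f(a\cdot z,b\cdot w)\qquad\text{for all }a,b\in\Z^g.\]
\end{thm}

The form $\omega_\can=\bigwedge_i dz_i/z_i$ trivializes $\omega$ over $K$, and evaluating a modular form on $(A_K,\omega_\can)$ gives its $q$-expansion. We recall from \cite[Sections IV.5 and V.1]{FC} that $\Ag$ is smooth over $\Z$ with irreducible fibers and that the $q$-expansion principle holds. In particular, $\Spec K\to\Ag$ is dominant, also after reduction modulo any prime. Moreover, a complex modular form with integral Fourier coefficients is defined over $\Z$.

\begin{remark}\label{rem:HO}
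By the formula for $\PP$, the dual of $A_K$ is uniformized by the torus $\Hom(\Z^g,\Gm)$, a point being sent to the line bundle with this constant multiplier. Passing to Lie algebras shows that $H^1(\Z^g;K)\to H^1(A_K,\OO)$ is an isomorphism. Both sides generate exterior algebras, so the same is true in every degree. In degree $g$, a generator of $H^g(\Z^g;\Z)$ is sent to $\pm\omega_\can^{-1}$.
\end{remark}

Let $\mathbb{G}$ be the analytic torus $(\Gm\otimes Y)^\an$, whose characters we write as $z^x$ for $x\in Y^\vee$. Then $(A_K\otimes\Lambda)^\an=\mathbb{G}/Y$, where
\[(y\cdot z)^x=q^{\beta(x+y)-\beta(x)-\beta(y)}z^x.\]
The local sections of $L_\Lambda$ are the functions on $\mathbb G$ that are invariant under the operators
\[(y*f)(z)=q^{\beta(y)}z^yf(y\cdot z),\qquad y\in Y,\]
and the rigidification is evaluation at $z=1$. Indeed, the matrix $\beta(y)$ and the character $z^y$ depend additively on $Q$, and for $Q=\alpha\alpha'$ this is Theorem \ref{thm:Mumford}. The monomials $e_x=q^{\beta(x)}z^x$ satisfy
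\begin{equation}\label{eq:shift}
y*e_x=e_{x+y},
\end{equation}
and $\Gamma$ permutes them through its action on $Y^\vee$.

Write a polytope as $\Delta=\{u:(x_j,u)\geq c_j\text{ for all }j\}$, with $x_j\in Y^\vee$ and $c_j\in\Z$. The inequalities $|z^{x_j}|\leq|q_{11}|^{c_j}$ define an affinoid open subset $U_\Delta\subset\mathbb{G}$ with ring of functions
\[K\langle\Delta\rangle=\Big\{\sum_{x\in Y^\vee}a_xz^x\ :\ v(a_x)+\min_{u\in\Delta}(x,u)\to\infty\Big\}.\]
The $U_\Delta$ cover $\mathbb{G}$. They satisfy $U_\Delta\cap U_{\Delta'}=U_{\Delta\cap\Delta'}$, where $U_\varnothing=\varnothing$, as well as $y\cdot U_\Delta=U_{\Delta+y}$ and $\gamma U_\Delta=U_{\gamma\Delta}$.

\begin{definition}
Let $\check C^k$ be the module of families of functions $f(\Delta_\bullet)\in K\langle\Delta_0\cap\dots\cap\Delta_k\rangle$, indexed by the $k$-simplices of $\KK(V)$, such that $f(\Delta_\bullet)=y*f(\Delta_\bullet+y)$ for all $y\in Y$. With the \v{C}ech differential, $\check C^*$ is a complex of $K[\Gamma]$-modules.
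\end{definition}

\begin{lemma}\label{lem:Cech}
The complex $\check C^*$ computes the cohomology of $L_\Lambda$ on $A_K\otimes\Lambda$ as an object of the derived category of $K[\Gamma]$-modules. The morphism $\res$ is represented by the chain map $\check C^*\to K$ that sends $f\in\check C^0$ to the value of $f(\{0\})$ at $z=1$.
\end{lemma}
\begin{proof}
The map $(\coprod_\Delta U_\Delta)/Y\to\mathbb{G}/Y$ is a $\Gamma$-equivariant surjective local isomorphism. The $k$-th term of its \v{C}ech nerve is $(\coprod_{\Delta_\bullet}U_{\Delta_0\cap\dots\cap\Delta_k})/Y$. This is a disjoint union of affinoids, since $Y$ acts freely on the set of polytopes. The sections of $L_\Lambda$ over it are $\check C^k$, and there is no higher cohomology. This shows the first claim. For the second, note that the point $1\in U_{\{0\}}$ is a $\Gamma$-invariant lift of the zero section to the covering.
\end{proof}

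\section{The $q$-expansion of the restriction map}\label{sec:computation}
We now compare the complexes $C^*_+$ and $\check C^*$.

\begin{construction}\label{con:theta}
For a coset $\mu$ and a cochain $\tau\in C^k_+$, set
\[\vartheta_\mu(\tau)(\Delta_\bullet)=\sum_{x\in\mu}\tau(\Delta_\bullet+x)\,e_x.\]
\end{construction}

\begin{lemma}
This defines a map $\vartheta_\mu\colon C^*_+\to\check C^*$ of complexes of $\Gamma$-modules.
\end{lemma}
\begin{proof}
Choose a positive set $C$ such that $\tau$ vanishes on $\KK(V\setminus C)$, and fix $\Delta_\bullet$. If $\tau(\Delta_\bullet+x)\neq0$, then some $\Delta_i+x$ meets $C$. All these $x$ lie in a bounded neighborhood of $C$, which is again positive. Thus $v(q^{\beta(x)})=Q(x)$ grows quadratically in $|x|$ on the nonzero terms, while $(x,u)$ grows at most linearly for $u\in\Delta_0$. Hence the series lies in $K\langle\Delta_0\cap\dots\cap\Delta_k\rangle$. By \eqref{eq:shift},
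\[y*\vartheta_\mu(\tau)(\Delta_\bullet+y)=\sum_{x\in\mu}\tau(\Delta_\bullet+x+y)\,e_{x+y}=\vartheta_\mu(\tau)(\Delta_\bullet).\]
Restriction to a smaller polytope does not change the coefficients of a series, so $\vartheta_\mu$ commutes with the differentials. It is equivariant because $\Gamma$ preserves $\mu$ and permutes the $e_x$.
\end{proof}

By Proposition \ref{prop:model} and Lemma \ref{lem:Cech}, the map $\vartheta_\mu$ induces on $H^d$ a homomorphism of $\Gamma$-modules
\[\theta_\mu\colon\Zor\to\VV_\Lambda(K).\]
We use the same symbol for the image of a generator of $\Zor$. The resulting family $(\theta_\mu)$ is well-defined up to a common sign, and in this sense it is natural for isometries of lattices.

\begin{example}\label{ex:definite}
If $\Lambda$ is positive definite, $V$ itself is a positive set and the generator is the constant cochain $1$. Thus $\theta_\mu=\sum_{x\in\mu}e_x$ is the usual theta function. By \eqref{eq:shift}, a function $\sum a_xe_x$ on $\mathbb G$ is invariant if and only if $a_x$ depends only on the coset of $x$. So the $\theta_\mu$ form a basis of $\VV_\Lambda(K)$.
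\end{example}

The following three lemmas will reduce the general case to this example.

\begin{lemma}\label{lem:product}
For $\Lambda=\Lambda_1\oplus\Lambda_2$, we have $\theta_{(\mu_1,\mu_2)}=\theta_{\mu_1}\otimes\theta_{\mu_2}$, up to a common sign.
\end{lemma}
\begin{proof}
Give $V=V_1\oplus V_2$ a product norm. As the group action plays no role here, we may restrict all cochains to polytopes of diameter at most $1$. This commutes with $\vartheta_\mu$. It does not change the cohomology of $C^*_+$ or $\check C^*$, since the covering arguments in Proposition \ref{prop:model} and Lemma \ref{lem:Cech} still apply.

The projections $p_i\colon V\to V_i$ send such polytopes to such polytopes. Let $\tau_i$ be a cocycle representing a generator for $\Lambda_i$ and vanishing on $\KK(V_i\setminus C_i)$, where $C_i$ is positive. If $\tau=p_1^*\tau_1\cup p_2^*\tau_2$ is nonzero on $\Delta_\bullet$, then some $p_1\Delta_j$ meets $C_1$ and some $p_2\Delta_k$ meets $C_2$. The polytopes of $\Delta_\bullet$ have a common point and diameter at most $1$, so they all lie in a fixed bounded neighborhood of $C_1\times C_2$. This is a positive set, and thus $\tau\in C^*_+$. It represents the cross product of two Thom classes, which is a generator by Lemma \ref{lem:Thom}. As $e_{(x_1,x_2)}=e_{x_1}e_{x_2}$, we have
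\[\vartheta_{(\mu_1,\mu_2)}(\tau)=p_1^*\vartheta_{\mu_1}(\tau_1)\cup p_2^*\vartheta_{\mu_2}(\tau_2).\qedhere\]
\end{proof}

\begin{lemma}\label{lem:H}
The isomorphism $\VV_H\cong\omega^{-1}$ of Example \ref{ex:H} sends $\theta$ to $\pm\omega_\can^{-1}$.
\end{lemma}
\begin{proof}
Let $V_0=\R^g\times0\subset V$ and let $\tau\in C^g_+$ represent a generator. The cohomology of $\OO$ on $A_K\times0$ is computed by the \v{C}ech complex built from the polytopes in $V_0$. Restricting $\vartheta(\tau)$ to $A_K\times 0$ gives the cocycle
\[\Delta_\bullet\mapsto\sum_{a,b\in\Z^g}\tau(\Delta_\bullet+(a,b))\,q^{\beta(a,b)}z^b.\]
The cochains with constant values form a subcomplex computing $H^*(V_0/\Z^g;K)$. Its inclusion is a quasi-isomorphism by Remark \ref{rem:HO}, and taking the coefficient of $z^0$ is a retraction onto it. Our cocycle is therefore cohomologous to its part with $b=0$. As $\beta(a,0)=0$, this part is
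\[\Delta_\bullet\mapsto\sum_{a\in\Z^g}\tau(\Delta_\bullet+(a,0)).\]
Since $Q$ vanishes on $V_0$, this subspace meets every positive set in a compact set and is complementary to $V_N^+$. Thus $\tau$ restricts to a generator of $H^g_c(V_0;\Z)$. The sum of its translates is its pushforward to $V_0/\Z^g$, which generates $H^g(V_0/\Z^g;\Z)$. Remark \ref{rem:HO} gives the result.
\end{proof}

\begin{lemma}\label{lem:unimodular}
If $P$ is a positive definite even unimodular lattice of rank $2k$, there is an isomorphism $\VV_P\cong\omega^{-k}$ on $\Ag$ that sends $\theta$ to $\omega_\can^{-k}$.
\end{lemma}
\begin{proof}
The Siegel theta series $f=\sum_{x\in P^g}q^{\beta(x)}$ is a modular form of weight $k$ with integral coefficients and hence a section of $\omega^k$ on $\Ag$. The section $\res$ of the line bundle $\VV_P^\vee$ satisfies $\res(\theta)=f$. We claim that these two sections have the same divisor. Neither vanishes on a fiber of $\Ag\to\Spec\Z$, as $f$ has constant term $1$. These fibers are irreducible, so it suffices to compare the divisors over $\C$. On the Siegel half space, the holomorphic theta function $\sum_xq^{\beta(x)}z^x$ trivializes $\VV_P$, and its value at $z=1$ is $f$. This proves the claim.

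As $\Ag$ is regular, there is thus an isomorphism $\VV_P^\vee\cong\omega^k$ taking $\res$ to $f$. Over the domain $K$ it takes $f\theta^{-1}$ to $f\omega_\can^k$, and we can cancel $f$.
\end{proof}

An indefinite even lattice has $H$ as an orthogonal summand if its rank exceeds the minimal number of generators of its discriminant group by at least $3$ \cite[Corollary 1.13.5]{Nik}. Applying this $s$ times, we find for large $a$ an isometry
\begin{equation}\label{eq:stable}
\Lambda\oplus E_8^{\oplus a}\cong P\oplus H^{\oplus s}
\end{equation}
with $P$ positive definite. It identifies $\Lambda^\vee/\Lambda$ with $P^\vee/P$.

\begin{prop}\label{prop:basis}
There is an isomorphism
\[\VV_\Lambda\cong\VV_P\otimes\omega^{-k},\qquad k=\tfrac12(n-\rk P),\]
on $\Ag$ that sends each $\theta_\mu$ to $\theta_\mu\otimes\omega_\can^{-k}$. The $\theta_\mu$ form a basis of $\VV_\Lambda(K)$, and $\Gamma$ acts on $\VV_\Lambda$ through the same character as on $\Zor$. If $\Lambda$ is unimodular, then $\VV_\Lambda\cong\omega^{-n/2}$, with $\theta$ corresponding to $\omega_\can^{-n/2}$.
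\end{prop}
\begin{proof}
By the three lemmas, \eqref{eq:stable} induces an isomorphism $\VV_\Lambda\otimes\omega^{-4a}\cong\VV_P\otimes\omega^{-s}$ that matches the distinguished elements up to a common sign, which we absorb into the isomorphism. As $k=s-4a$, this is the first claim. The $\theta_\mu$ form a basis by Example \ref{ex:definite}. They are equivariant maps from $\Zor$, so the statement about the action holds over $K$. It follows on $\Ag$, since $\Ag$ is integral and $\Spec K\to\Ag$ is dominant. For the last claim apply Lemma \ref{lem:unimodular} to $P$.
\end{proof}

As $\Gamma$ is arithmetic, $\Z$ has a resolution by finitely generated free $\Z[\Gamma]$-modules \cite{BS}. Thus $H^d(\Gamma;\Zor)$ is finitely generated, and
\begin{equation}\label{eq:flat}
H^d(\Gamma;\Zor\otimes F)\cong H^d(\Gamma;\Zor)\otimes F
\end{equation}
for every torsion-free abelian group $F$. Pulling $\Theta_\Lambda$ back to $K$ and composing with $\theta_\mu$ therefore gives an element
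\[\Theta_\Lambda(\theta_\mu)\in\Ext^d_\Gamma(\Zor,K)\cong H^d(\Gamma;\Zor)\otimes K.\]
For a finitely generated abelian group $M$, an element of $M\otimes K$ is determined by its coefficients in $M$, as one checks for cyclic $M$.

\begin{thm}\label{thm:main}
We have $\Theta_\Lambda(\theta_\mu)=\sum_\beta Z(\beta,\mu)\,q^\beta$.
\end{thm}
\begin{proof}
The complexes $C_+^*$ and $\check C^*$ have cohomology only in degree $d$. Hence $\vartheta_\mu$ represents $\theta_\mu[-d]$ in the derived category of $\Gamma$-modules. By Lemma \ref{lem:Cech}, the class $\Theta_\Lambda(\theta_\mu)$ is thus represented by the chain map $C^*_+\to K$ that sends $\tau\in C^0_+$ to
\[\vartheta_\mu(\tau)(\{0\})\big|_{z=1}=\sum_{x\in\mu}\tau(\{x\})\,q^{\beta(x)}.\]
By Proposition \ref{prop:model}, its coefficient of $q^\beta$ represents $Z(\beta,\mu)$.
\end{proof}

\section{Integral modularity}\label{sec:modularity}
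To state the modularity theorem at all primes, we need an integral model of the Weil representation. We take the one provided by the theta functions of a positive definite lattice (cf.\ \cite{Can}). Let $P$ and $k$ be as in Proposition \ref{prop:basis}.

\begin{definition}
Let $M$ be an abelian group. For a section $F$ of $\VV_P^\vee\otimes\omega^k\otimes M$ on $\Ag$, define its \emph{$q$-expansions} $F_\mu\in M\otimes K$ by $F(\theta_\mu)=F_\mu\,\omega_\can^k$. We call $F$ a \emph{Siegel modular form of genus $g$ and weight $\frac n2$ for the Weil representation of $\Lambda$, with coefficients in $M$}, if the $F_\mu$ involve only positive semidefinite $\beta$.
\end{definition}

For $M=\C$ this gives the classical notion, because the holomorphic theta functions of $P$ trivialize $\VV_P$ on the Siegel half space and transform under the Weil representation with weight $\frac12\rk P$. By Proposition \ref{prop:basis}, the definition does not depend on $P$. For unimodular $\Lambda$ it describes sections of $\omega^{n/2}\otimes M$ that are holomorphic at the cusp, i.e.\ modular forms in the sense of \cite{Katz} and \cite{FC}.

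The $q$-expansion principle holds in its usual form. A section is determined by its $q$-expansions, since by d\'evissage it suffices to see this for $M=\Z$ and $M=\Z/p$, where it follows from the dominance of $\Spec K\to\Ag$. Applying this to $M/M'$ shows that a form whose Fourier coefficients lie in a subgroup $M'\subset M$ has coefficients in $M'$.

\begin{thm}\label{thm:modular}
There is a unique Siegel modular form $F$ of genus $g$ and weight $\frac n2$ for the Weil representation of $\Lambda$, with coefficients in $H^{gs}(\Gamma;\Zor)$, such that
\[F_\mu=\sum_\beta Z(\beta,\mu)\,q^\beta\qquad\text{for all }\mu.\]
\end{thm}
\begin{proof}
By Proposition \ref{prop:basis}, the equivariant vector bundle $\VV_\Lambda$ is the tensor product of $\Zor$ and $\VV_P\otimes\omega^{-k}$, with trivial action on the latter. Consider a map $\Spec R\to\Ag$ with $R$ torsion-free. By \eqref{eq:flat}, the pullback of $\Theta_\Lambda$ is an element of
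\[H^d\big(\Gamma;\Zor\otimes(\VV_P^\vee\otimes\omega^k)(R)\big)\cong(\VV_P^\vee\otimes\omega^k)(R)\otimes H^d(\Gamma;\Zor),\]
and it is natural in $R$. As $\Ag$ is flat over $\Z$, these elements define a section $F$ of the quasi-coherent sheaf $\VV_P^\vee\otimes\omega^k\otimes H^d(\Gamma;\Zor)$. Its $q$-expansions are obtained by taking $R=K$ and are given by Theorem \ref{thm:main}. Only positive semidefinite $\beta$ occur in them.
\end{proof}

Corollary \ref{cor:lift} follows by applying the homomorphism $H^d(\Gamma;\Zor)\to\Z/m$ defined by $c$.

\begin{proof}[Proof of Corollary \ref{cor:Pic}]
Let $g=1$ and $s=2$, and let $\Gamma_0\subset\Gamma$ be a subgroup of finite index that preserves the orientation of $\NN$. Then $D$ is a component of the space of negative isotropic lines in $\Lambda_\C$, and $\mathcal{X}=[D/\Gamma_0]$ is a smooth algebraic Deligne--Mumford stack. Let $\lambda$ be the tautological line bundle. The bilinear form identifies $\NN$ with the real bundle underlying $\lambda^{-1}$, and the section defined by $x$ becomes holomorphic. For this orientation, $Z(m,\mu)$ is thus the first Chern class of the Heegner divisor $\sum_xD_x$ if $m>0$. Moreover, $Z(0,0)=c_1(\lambda^{-1})$, and $Z(0,\mu)=0$ for $\mu\neq0$.

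By the $q$-expansion principle, it remains to see that $c_1\colon\Pic(\mathcal X)\to H^2(\Gamma_0;\Z)$ is injective. Choose a finite \'etale Galois cover $X$ of $\mathcal X$ by a smooth variety. As $r\geq3$, the group $SO(r,2)$ has property (T), so $H^1(X;\Q)=0$. A smooth compactification of $X$ therefore has trivial Picard variety, and $\Pic(X)$ is finitely generated. So is $\OO(X)^\times/\C^\times$, and the Hochschild--Serre spectral sequence shows that $\Pic(\mathcal X)$ is finitely generated. By the Kummer sequence, an element in the kernel of $c_1$ is divisible by every integer. Hence it is zero.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:Sturm}]
Let $j=\lfloor n/24\rfloor$ and let $M$ be the quotient of $H^s(\Gamma;\Zor)$ by $Z(0),\dots,Z(j)$. The image of $F$ with coefficients in $M$ has $q$-expansion divisible by $q^{j+1}$. Dividing by the $(j+1)$-st power of the discriminant gives a modular form of weight $\frac n2-12(j+1)<0$ that is holomorphic at the cusp. Such a form is zero. Thus all $Z(m)$ vanish in $M$.
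\end{proof}

\begin{example}\label{ex:Hasse}
Let the cyclic group $C_p$ act on $\Lambda_0=\Z[\zeta_p]$ and hence on the hyperbolic lattice $\Lambda=\Lambda_0\oplus\Hom(\Lambda_0,\Z)$ of signature $(p-1,p-1)$. We restrict the special cycles to $C_p$, using a fixed point $N\in D$. The action on $V\setminus0$ is free. For $\beta\neq0$, the restriction of $Z(\beta)$ is therefore a sum of transfers from the trivial group, and so it vanishes. The restriction of $Z(0)$ is the Euler class of $N^g$, which generates $H^d(C_p;\Zor)\cong\Z/p$. Thus the theta lift of a suitable generator is a modular form of weight $p-1$ over $\mathbb{F}_p$ with $q$-expansion $1$. This is the Hasse invariant.

For $g=1$ and $p=2$ or $3$ there is no nonzero complex modular form of this weight and level one. So Theorem \ref{thm:modular} would be false if we allowed only reductions of modular forms over $\Z$.
\end{example}

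\section{Theta series in topological modular forms}\label{sec:TMF}
We finally explain what Theorem \ref{thm:main} says about the spectra of \cite{GM}. Let $g=1$ and let $\Lambda$ be unimodular. Denote by $\Ef\to\Mf$ the universal oriented spectral elliptic curve, so that $\Ell(\B\T_\Lambda)=\Ef\otimes\Lambda$. To avoid a clash with the group $\Gamma$, we write $\mathcal F(\mathsf X)$ for the spectrum of global sections of a sheaf $\mathcal F$ on $\mathsf X$.

\begin{definition}
A \emph{twist of level $Q$} is a locally free sheaf $\LL$ of rank one on $\Ef\otimes\Lambda$, trivialized along the zero section, such that $\pi_0\LL\cong L_\Lambda$. The twists form a space $\Tw(\Lambda)$ with an action of $\Gamma$. A \emph{family of twists} over a space $B$ is a map $B\to\Tw(\Lambda)_{h\Gamma}$.
\end{definition}

Twists exist. Indeed, by \cite[Section 9]{GM} the reduced elliptic cohomology of the sphere of the tautological representation of $\T$ is an invertible sheaf lifting $\OO(-e)$. Up to a line bundle on the base, $\PP$ and hence $L_\Lambda$ is a tensor product of pullbacks of $\OO(\pm e)$ along characters. The resulting twists are those by virtual representations, as used in \cite{LY} and \cite{GKMP}.

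\begin{construction}
Let $\LL$ be a family of twists over $B$. By Lemma \ref{lem:index}, the pushforward of each twist to $\Mf$ has homotopy sheaves $\VV_\Lambda\otimes\omega^j$ in the degrees $2j-s$ and no others. It is thus invertible. Taking global sections is a symmetric monoidal equivalence from quasi-coherent sheaves on $\Mf$ to $\TMF$-modules \cite{MM}. So the twisted fixed points $\WW=\LL(\Ef\otimes\Lambda)$ form a local system of invertible $\TMF$-modules on $B$. Restriction to the trivial group defines a twisted $\TMF$-cohomology class
\[\Theta^{\mathrm{top}}\in\pi_0\lim_B\Hom_{\TMF}(\WW,\TMF).\]
\end{construction}

Let $R$ be an $E_\infty$-ring with an oriented elliptic curve whose underlying curve is the Tate curve over $\pi_0R=\Z(\!(q)\!)$. The example to have in mind is Tate K-theory (see \cite[Section 4.3]{Lur09} and \cite{Dav}).

\begin{thm}
The image of $\Theta^{\mathrm{top}}$ in $\pi_0\lim_B\Hom_\TMF(\WW,R)$ has Atiyah--Hirzebruch filtration at least $s$. It is represented on the $E_2$-page by the pullback to $B$ of
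\[\sum_{m\geq0}Z(m)\,q^m\in H^s\big(\Gamma;\Zor\otimes\Z(\!(q)\!)\big).\]
\end{thm}
\begin{proof}
Let $\mathsf X$ be the base change of $\Ef\otimes\Lambda$ to $R$ and $\LL_R$ the pullback of $\LL$. By flatness, $\mathsf X$ and $\LL_R$ are base changed from their connective covers over $\tau_{\geq0}R$. Let $\WW'$ be the local system of global sections of $\tau_{\geq0}\LL_R$, with its restriction map $\WW'\to\tau_{\geq0}R$. Global sections are computed by a finite \v{C}ech complex, so $\WW'$ is bounded below and its formation commutes with base change. Extending scalars to $R$ gives the image of $\Theta^{\mathrm{top}}$. Extending scalars to $\pi_0R$ gives $\res\colon\VV_\Lambda(K)[-s]\to K$, where $K=\Z(\!(q)\!)$. This map of local systems is pulled back from $B\Gamma$, because rigidified line bundles have no automorphisms.

It follows that each stalk of $\WW'$ is free on one generator of degree $-s$. Hence the dual of $\WW'$ is the $s$-connective cover of $\Hom_\TMF(\WW,R)$, and $\theta$ identifies its lowest homotopy group with $\Zor\otimes K$. We have lifted our class to this cover, and Theorem \ref{thm:main} computes the image of the lift in $H^s(B;\Zor\otimes K)$.
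\end{proof}

Suppose now that $B$ is a point. Every invertible $\TMF$-module is a suspension of $\TMF$ \cite{MS}. Choosing an equivalence $\WW\simeq\Sigma^i\TMF$ thus turns $\Theta^{\mathrm{top}}$ into an element of $\pi_i\TMF$, as in \cite{GKMP}. In the next statement, $\Delta$ denotes the discriminant.

\begin{cor}
If $\Lambda$ is positive definite, the modular form underlying $\Theta^{\mathrm{top}}\in\pi_i\TMF$ is
\[\pm\Delta^{(i-n)/24}\sum_{x\in\Lambda}q^{Q(x)}.\]
\end{cor}
\begin{proof}
The generator of $\WW$ defines a nowhere vanishing section of $\VV_\Lambda\otimes\omega^{i/2}\cong\omega^{(i-n)/2}$. The only such sections over $\Z$ are $\pm\Delta^{(i-n)/24}$. Now use Theorem \ref{thm:main}.
\end{proof}

\begin{remark}
We have determined only the leading term of $\Theta^{\mathrm{top}}$, and we have not constructed a family of twists over $B\Gamma$ itself. Neither is needed for Theorem \ref{thm:modular}. Since special cycles are pullbacks of Thom classes, they make sense in twisted stable cohomotopy. We expect that for a suitable family of twists their images in K-theory give the full $q$-expansion of $\Theta^{\mathrm{top}}$.
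\end{remark}

\begin{thebibliography}{GKMP25}

\bibitem[And00]{Ando} M.~Ando, \emph{Power operations in elliptic cohomology and representations of loop groups}, Trans. Amer. Math. Soc. 352 (2000).

\bibitem[BCG20]{BCG} N.~Bergeron, P.~Charollois and L.~Garc\'ia, \emph{Transgressions of the Euler class and Eisenstein cohomology of $GL_N(\Z)$}, Jpn. J. Math. 15 (2020).

\bibitem[BL91]{BL} S.~Bosch and W.~L\"utkebohmert, \emph{Degenerating abelian varieties}, Topology 30 (1991).

\bibitem[Bor99]{Bor} R.~Borcherds, \emph{The Gross--Kohnen--Zagier theorem in higher dimensions}, Duke Math. J. 97 (1999).

\bibitem[Bra24]{Bra} R.~Branchereau, \emph{The Kudla--Millson form via the Mathai--Quillen formalism}, Canad. J. Math. 76 (2024).

\bibitem[BS73]{BS} A.~Borel and J.-P.~Serre, \emph{Corners and arithmetic groups}, Comment. Math. Helv. 48 (1973).

\bibitem[BW15]{BR} J.~H.~Bruinier and M.~Westerholt-Raum, \emph{Kudla's modularity conjecture and formal Fourier--Jacobi series}, Forum Math. Pi 3 (2015).

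\bibitem[Can16]{Can} L.~Candelori, \emph{The transformation laws of algebraic theta functions}, preprint, 2016.

\bibitem[Dav25]{Dav} J.~M.~Davies, \emph{On the derived Tate curve and global smooth Tate K-theory}, preprint, 2025.

\bibitem[DI04]{DI} D.~Dugger and D.~Isaksen, \emph{Topological hypercovers and $\mathbb{A}^1$-realizations}, Math. Z. 246 (2004).

\bibitem[FC90]{FC} G.~Faltings and C.-L.~Chai, \emph{Degeneration of abelian varieties}, Springer, 1990.

\bibitem[FK18]{FK} K.~Fujiwara and F.~Kato, \emph{Foundations of rigid geometry I}, European Mathematical Society, 2018.

\bibitem[Fuk02]{Fuk} K.~Fukaya, \emph{Mirror symmetry of abelian varieties and multi-theta functions}, J. Algebraic Geom. 11 (2002).

\bibitem[Gar18]{Gar} L.~Garc\'ia, \emph{Superconnections, theta series, and period domains}, Adv. Math. 329 (2018).

\bibitem[GKMP25]{GKMP} S.~Gukov, V.~Krushkal, L.~Meier and D.~Pei, \emph{A new approach to $(3+1)$-dimensional TQFTs via topological modular forms}, preprint, 2025.

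\bibitem[GM23]{GM} D.~Gepner and L.~Meier, \emph{On equivariant topological modular forms}, Compos. Math. 159 (2023), 2638--2693.

\bibitem[GZ98]{GZ} L.~G\"ottsche and D.~Zagier, \emph{Jacobi forms and the structure of Donaldson invariants for $4$-manifolds with $b_+=1$}, Selecta Math. 4 (1998).

\bibitem[Hop02]{Hop} M.~J.~Hopkins, \emph{Algebraic topology and modular forms}, Proceedings of the ICM (Beijing, 2002), Vol.~I.

\bibitem[Hub94]{Hub} R.~Huber, \emph{A generalization of formal schemes and rigid analytic varieties}, Math. Z. 217 (1994).

\bibitem[HZ76]{HZ} F.~Hirzebruch and D.~Zagier, \emph{Intersection numbers of curves on Hilbert modular surfaces and modular forms of Nebentypus}, Invent. Math. 36 (1976).

\bibitem[Kat73]{Katz} N.~Katz, \emph{$p$-adic properties of modular schemes and modular forms}, Lecture Notes in Math. 350, Springer, 1973.

\bibitem[KM90]{KM} S.~Kudla and J.~Millson, \emph{Intersection numbers of cycles on locally symmetric spaces and Fourier coefficients of holomorphic modular forms in several complex variables}, Publ. Math. IH\'ES 71 (1990).

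\bibitem[KS01]{KoS} M.~Kontsevich and Y.~Soibelman, \emph{Homological mirror symmetry and torus fibrations}, in: Symplectic geometry and mirror symmetry, World Scientific, 2001.

\bibitem[KS25]{KS} G.~Kings and J.~Sprang, \emph{Eisenstein--Kronecker classes, integrality of critical values of Hecke $L$-functions and $p$-adic interpolation}, Ann. of Math. 202 (2025).

\bibitem[Loo76]{Loo} E.~Looijenga, \emph{Root systems and elliptic curves}, Invent. Math. 38 (1976).

\bibitem[Lur09]{Lur09} J.~Lurie, \emph{A survey of elliptic cohomology}, in: Algebraic topology, Abel Symp. 4, Springer, 2009.

\bibitem[LY24]{LY} Y.-H.~Lin and M.~Yamashita, \emph{Topological elliptic genera I---The mathematical foundation}, arXiv:2412.02298.

\bibitem[MM15]{MM} A.~Mathew and L.~Meier, \emph{Affineness and chromatic homotopy theory}, J. Topol. 8 (2015).

\bibitem[MS16]{MS} A.~Mathew and V.~Stojanoska, \emph{The Picard group of topological modular forms via descent theory}, Geom. Topol. 20 (2016).

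\bibitem[Mum70]{Mum70} D.~Mumford, \emph{Abelian varieties}, Oxford University Press, 1970.

\bibitem[Mum72]{Mum72} D.~Mumford, \emph{An analytic construction of degenerating abelian varieties over complete rings}, Compos. Math. 24 (1972).

\bibitem[Nik80]{Nik} V.~V.~Nikulin, \emph{Integral symmetric bilinear forms and some of their applications}, Math. USSR Izv. 14 (1980).

\bibitem[Pol05]{Pol} A.~Polishchuk, \emph{Indefinite theta series of signature $(1,1)$ from the point of view of homological mirror symmetry}, Adv. Math. 196 (2005).

\bibitem[Rez20]{Rezk} C.~Rezk, \emph{Looijenga line bundles in complex analytic elliptic cohomology}, Tunis. J. Math. 2 (2020).

\bibitem[SV24]{SV} R.~Sharifi and A.~Venkatesh, \emph{Eisenstein cocycles in motivic cohomology}, Compos. Math. 160 (2024).

\bibitem[Zha09]{Zha} W.~Zhang, \emph{Modularity of generating functions of special cycles on Shimura varieties}, Ph.D. thesis, Columbia University, 2009.

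\bibitem[Zwe02]{Zwe} S.~Zwegers, \emph{Mock theta functions}, Ph.D. thesis, Universiteit Utrecht, 2002.

\end{thebibliography}
\end{document}
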